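\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rM}{\mathrm{M}}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Hermitian lattices and superspecial isogeny graphs]{Similitudes of quaternion Hermitian lattices and paths in superspecial isogeny graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

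\begin{document}

\begin{abstract}
We give an algorithm which finds a similitude of prescribed smooth multiplier between any two positive definite unimodular Hermitian lattices of rank $g\ge 2$ over a maximal order in the quaternion algebra ramified at $p$ and~$\infty$. Its expected running time is polynomial in the length of the input, uniformly in $g$, and the proof is unconditional. This solves the Kohel--Lauter--Petit--Tignol path problem for principally polarised superspecial abelian varieties of every dimension $g\ge2$. The earlier algorithms for this problem are heuristic and treat $g=2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is an algorithmic form of strong approximation for definite quaternion unitary groups. Any two unimodular Hermitian lattices of the same rank over a maximal order of prime discriminant $p$ become isometric after inverting any one prime $\ell\neq p$. We show that, in rank at least two, such an isometry can be found in expected polynomial time.

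These lattices classify principally polarised superspecial abelian varieties, and their similitudes are the polarised isogenies. Our theorem therefore finds paths in superspecial isogeny graphs of any dimension $g\ge2$, once the lattices of the two endpoints are known.

\subsection{Similitudes of Hermitian lattices}

Let $B$ be the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$, and let $\cO$ be a maximal order in $B$. A \textbf{Hermitian lattice} is a finitely generated torsion-free right $\cO$-module $L$ with a positive definite Hermitian form $h\colon L\times L\to\cO$. It is \textbf{unimodular} if it is equal to its dual for $h$. A \textbf{similitude of multiplier $\mu$} is an $\cO$-linear map $f\colon L\to L'$ satisfying $h'(fx,fy)=\mu h(x,y)$. The \textbf{path problem} asks for a similitude between two given unimodular lattices whose multiplier is a power of a given prime, or is a product of small prime powers.

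In rank one this is the quaternion isogeny path problem. Kohel, Lauter, Petit and Tignol \cite{KLPT14} solved it heuristically. Wesolowski \cite{Wes22} gave a rigorous solution assuming the generalised Riemann hypothesis, and deduced the equivalence of the supersingular isogeny path and endomorphism ring problems under that hypothesis.

In rank two, the first polynomial-time algorithm is the KLPT$^2$ algorithm of Castryck, Decru, Kutas, Laval, Petit and Ti \cite{CDK25}. It is heuristic, is stated for $p\equiv3\bmod4$, and produces multipliers of size about $p^{25}$. Page, Robert and Soumier \cite{PRS26} lowered this to about $p^{15.5}$ by first splitting the lattice and then using the rank one algorithm. Montessinos \cite{Mon26}, whose reductions between problems on abelian surfaces carry the assumptions of KLPT$^2$, remarks that an unconditional algorithm in rank two seems unlikely to precede one in rank one. We know of no earlier polynomial-time algorithm, even a heuristic one, in rank $g\ge3$.

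Our main theorem covers every prime $p$ and every rank $g\ge 2$. It uses no heuristic, no hypothesis on $L$-functions and no factoring oracle.

\begin{theorem}\label{main}
There are an absolute constant $C_1$ and a Las Vegas algorithm with the following specification. The input consists of:
\begin{enumerate}[(i)]
\item a prime $p$ and a maximal order $\cO\subset B$;
\item unimodular Hermitian $\cO$-lattices $L$ and $L'$ of the same rank $g\ge2$;
\item a positive integer $a$, and integers $N_1,\dots,N_{3g+3}\ge(2^gp)^{C_1}$ which are coprime to~$p$.
\end{enumerate}
The output is a similitude $L\to L'$ of multiplier $a\,(N_1\cdots N_{3g+3})^2$. The expected running time is bounded by a polynomial in the length of the input, and this polynomial does not depend on $g$.
\end{theorem}

\subsection{Applications to superspecial abelian varieties}\label{ss:applications}

Let $E/\FF_{p^2}$ be a supersingular elliptic curve whose Frobenius is $\pm p$, and put $\cO=\End(E)$. Let $\lambda_0$ be the product polarisation on $E^g$. We recall the dictionary of Ibukiyama, Katsura and Oort \cite[\S2]{IKO86}; see also \cite{JZ20}. For $g\ge2$, every principally polarised superspecial abelian variety of dimension $g$ over $\overline{\FF}_p$ is isomorphic to $(E^g,\lambda_0\Theta)$ for a positive definite Hermitian matrix $\Theta\in\GL_g(\cO)$. Its lattice is $\cO^g$ with the form $x^*\Theta y$. A matrix $X\in\rM_g(\cO)$ pulls back $\lambda_0\Theta'$ to $\mu\lambda_0\Theta$ if and only if
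\[ X^*\Theta'X=\mu\Theta. \]
Similitudes of prime multiplier $\ell\ne p$ are thus the edges of the $(\ell,\dots,\ell)$-isogeny graph. Jordan and Zaytman \cite{JZ20} proved that this graph is connected. Our first corollary constructs the paths.

\begin{corollary}\label{cor-path}
There is an absolute constant $C_2$ with the following property. Let $L$ and $L'$ be as in Theorem~\ref{main}, let $\ell\ne p$ be a prime, and let $k$ be an integer such that
\[ k\ge C_2\,g\Bigl(1+\frac{g+\log p}{\log\ell}\Bigr). \]
In expected time polynomial in $k$ and the length of the input, one can compute a chain $L=L_0\supset L_1\supset\dots\supset L_k$ in which each $(L_i,\ell^{-i}h)$ is unimodular, together with an isometry from $L'$ to $(L_k,\ell^{-k}h)$.
\end{corollary}

For fixed $g$ and $\ell$, this gives paths of length $O(\log p)$, which is the best possible order of magnitude. Indeed, the graph has degree $\prod_{i=1}^g(\ell^i+1)$ and, by the mass formula \cite{Eke87}, it has $\gg_g p^{g(g+1)/2}$ vertices.

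The second corollary is a constructive Deuring correspondence in dimension $g$. It converts a matrix $\Theta$ into a presentation of the associated variety as a quotient of~$E^g$.

\begin{corollary}\label{cor-deuring}
Suppose that a basis of $\cO=\End(E)$ can be evaluated at points of $E$ in polynomial time. Given $g\ge2$ and $\Theta$ as above, one can compute in expected polynomial time:
\begin{enumerate}[(i)]
\item a squarefree integer $N$, coprime to $2p$, whose prime factors are $O(g(g+\log p))$;
\item an isogeny $X\colon(E^g,\lambda_0)\to(E^g,\lambda_0\Theta)$ of multiplier $N^2$;
\item generators of the $r$-primary part of $\ker X$, for each prime $r\mid N$.
\end{enumerate}
\end{corollary}

Kernels of this kind are the input to the algorithms which compute quotients in theta coordinates, such as \cite{LR12}. For $g=2$, a heuristic version of the constructive correspondence appears in \cite{CDK25}.

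\subsection{Proof strategy for Theorem~\ref{main}}

It suffices to connect $L$ to the standard lattice $\cO^g$. We do this by a Gram--Schmidt process. At each stage we reduce the current lattice, find a vector of prescribed norm $N^2$, and pass to the Kneser neighbour \cite{Kne57} in which this vector, divided by $N$, spans an orthogonal summand. Inductions which alternate reduction with passage to an orthogonal complement are used for forms over division algebras in \cite[\S4]{DO23}, where the aim is to bound an index. Here we have to prescribe the index. The neighbour construction keeps the complement unimodular, so the size of the data does not grow during the induction.

The vector is found in a sublattice of rank two, that is, in eight integer variables. We put two of these variables into the shape $m(y_1^2+y_2^2)$ and choose the other six at random until the remainder is $m$ times a prime. This device comes from \cite{RS86} and is also central to \cite{KLPT14,Wes22}. In rank one only two variables are left to vary, and the analysis is delicate. With six, Hardy's form of the circle method \cite{Har20} is enough, and the only fact needed about primes is their density in the class $1\bmod4$.

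The process ends with a lattice $\cO^{g-1}\perp I$, where $I$ has rank one. At this point, splitting methods such as that of \cite{PRS26} call on the rank one algorithm. We instead connect $\cO\perp\cO$ to $\cO\perp I$ by two reflections, whose defining vectors again solve an equation in eight variables. Approximating the vectors of reflections is the mechanism of Kneser's proof of strong approximation for spin groups \cite{Kne56}. The fact that two reflections suffice is a version of Whitehead's lemma, obtained from three directions at a vertex of the Bruhat--Tits tree.

\subsection{Remarks on effectivity and scope}

All constants are effective, but we have not calculated $C_1$. For $g=2$ we do not claim multipliers as small as the heuristic ones of \cite{CDK25,PRS26}. The paths in Corollary~\ref{cor-path} may backtrack. Our method gives nothing for $g=1$, and it does not address the problem of finding $\Theta$ from equations for a variety.

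\subsection{Outline of the paper}

Section~\ref{s:lattices} contains preliminaries on lattices and shows how to solve quadratic congruences and quaternion norm equations without factoring. Section~\ref{s:representation} solves the equation in eight variables. We prove Theorem~\ref{main} in section~\ref{s:proof} and its corollaries in section~\ref{s:corollaries}.

\subsection{Notation}

Hermitian forms satisfy $h(xa,yb)=\bar a\,h(x,y)\,b$. We put
\[ Q(x)=h(x,x),\qquad T(x,y)=\trd h(x,y). \]
Thus $Q$ is an integral quadratic form with polar form $T$. We write $\det L$ for the determinant of $T$ on a $\ZZ$-basis of $L$. The rank of a Hermitian lattice is its rank over $\cO$. The order $\cO$ carries the form $\bar xy$, and $\cO^g$ is an orthogonal sum. The letter $r$ always denotes a prime, and a subscript $r$ or $p$ denotes completion.

An order is given by a multiplication table. A lattice is given by a Gram matrix for $T$ and matrices for the action of $\cO$. These determine $h$, since $\trd(h(x,y)a)=T(x,ya)$. The \textbf{height} of a rational vector or matrix is the largest absolute value of a numerator or denominator of an entry.

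We say that an object \textbf{can be computed} if it is the output of a Las Vegas algorithm with polynomial expected running time. Linear algebra over $\ZZ$ and LLL reduction \cite{LLL82} take polynomial time. In bounded dimension they also change heights at most polynomially. The constants $C_i$ and all implied constants are absolute.

\section{Hermitian lattices and norm equations}\label{s:lattices}

This section collects the algebraic tools. The main outcome is Corollary~\ref{norm-equation}, which solves $\nrd\xi=a$ without knowing the factors of $a$. We refer to \cite{Voi21} for the standard theory of maximal orders.

\subsection{Duality and reduced bases}

Let $\fP$ be the two-sided ideal of $\cO$ with $\fP^2=p\cO$. The dual of $\cO$ for the reduced trace is $\fP^{-1}$. For a full $\cO$-lattice $L$ in a Hermitian space $V$, put
\[ L^\#=\{x\in V:h(x,L)\subset\cO\},\qquad L^\vee=\{x\in V:T(x,L)\subset\ZZ\}. \]
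Then $L^\vee=L^\#\fP^{-1}$ and $L^{\#\#}=L$. Every $\cO$-lattice is locally free. In particular, a unimodular lattice of rank one is generated at each prime $r$ by a vector $e$ with $Q(e)\in\ZZ_r^\times$.

\begin{lemma}\label{reduced}
Let $L$ be unimodular of rank $g$.
\begin{enumerate}[(i)]
\item We have $\det L=p^{2g}$. The form $T$ has rank $4g$ modulo each $r\ne p$, and rank $2g$ modulo $p$.
\item Every LLL-reduced $\ZZ$-basis $b_1,\dots,b_{4g}$ of $L$ satisfies $T(b_i,b_i)\le2^{4g}p$.
\item If $L'$ is unimodular of rank $g$ and $f\colon L\to L'$ is a similitude of multiplier $\mu$, then $\mu f^{-1}$ is a similitude $L'\to L$ of multiplier $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $L^\vee/L=L\fP^{-1}/L$ is isomorphic to $(\ZZ/p\ZZ)^{2g}$, which gives (i).

Let $b^*$ be the last Gram--Schmidt vector of the basis. Then $b^*/T(b^*,b^*)$ lies in $L^\vee$. Since $Q(L^\vee)\subset p^{-1}\ZZ$, we obtain $T(b^*,b^*)\le p$. By \cite[Proposition~1.6]{LLL82}, $T(b_i,b_i)\le2^{4g-1}T(b^*,b^*)$ for every $i$. This gives (ii).

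For (iii), if $x\in L$ and $y\in L'$, then $h(\mu f^{-1}y,x)=h'(y,fx)\in\cO$. Hence $\mu f^{-1}y\in L^\#=L$.
\end{proof}

From now on, every unimodular lattice and every maximal order that we meet is given a reduced basis. The multiplication table of the order then has height $p^{O(1)}$. If a lattice of rank at most two has a Gram matrix of height at most $H$, then the matrices of the action of $\cO$ have height $(Hp)^{O(1)}$, by the Cauchy--Schwarz inequality and Cramer's rule.

\subsection{Quadratic congruences}

We shall meet moduli whose factorisation is unknown. They are handled by the following theorem of Adleman, Estes and McCurley, which is an unconditional form of an algorithm of Pollard and Schnorr.

\begin{theorem}[\cite{AEM87}]\label{aem}
Given an odd positive integer $K$ and integers $c,n$ coprime to $K$, a solution of $x^2-cy^2\equiv n\bmod K$ can be computed.
\end{theorem}

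\begin{lemma}\label{congruence}
Let $Q$ be an integral quadratic form on $\ZZ^s$ with polar form $T$, and let $n$ and $K\ge1$ be integers. Suppose that, for each $r\mid K$, the rank of $T$ modulo $r$ is at least $2$, and is at least $3$ if $r\mid n$. Then one can compute $x,z\in\ZZ^s$, with coordinates in $[0,K)$, such that
\[ Q(x)\equiv n,\qquad T(x,z)\equiv1\pmod K. \]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we may treat coprime factors of $K$ separately.

Suppose that $K$ is a power of $2$. The form $T$ is alternating modulo $2$, so linear algebra gives a non-degenerate subspace of $\FF_2^s$ which has dimension $2$ if $n$ is odd and dimension $4$ if $n$ is even. This subspace contains a non-zero $x$ with $Q(x)\equiv n$, and a $z$ with $T(x,z)\equiv1$. We find them by search, lift $x$ along the line $x+\ZZ z$ by Hensel's lemma, and rescale $z$.

Suppose that $K$ is odd. If an integer $c$ is neither a unit nor nilpotent modulo $K$, then $\gcd(K,c^{\lceil\log_2K\rceil})$ splits $K$ into coprime factors. Whenever this happens below, we start again with each factor. There are at most $\log_2K$ such splittings. We may therefore assume that $n$, and each matrix entry that we meet, is a unit or is nilpotent.

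Apply symmetric Gaussian elimination to $T$ modulo $K$. A symmetric matrix with a unit entry takes a unit value at a basis vector or at a sum of two basis vectors. The hypothesis on ranks thus gives orthogonal vectors $e_1,e_2$ with $Q(e_i)$ units, and a third such vector $e_3$ if $n$ is nilpotent.

If $n$ is a unit, Theorem~\ref{aem} gives $x\in\ZZ e_1+\ZZ e_2$ with $Q(x)\equiv n$, and $T(x,x)$ is a unit. If $n$ is nilpotent, the theorem applied to the unit $n-Q(e_3)$ gives $x\in\ZZ e_1+\ZZ e_2+e_3$ with $Q(x)\equiv n$, and $T(x,e_3)$ is a unit. We take $z$ to be a multiple of $x$ or of $e_3$ respectively.
\end{proof}

\subsection{Lattices of rank one}

\begin{lemma}\label{ideal}
Given a positive integer $a$, one can compute a right ideal $I_a\subset\cO$ of reduced norm $a$. With the form $\bar xy/a$, it is a unimodular lattice.
\end{lemma}

\begin{proof}
Write $a=p^ea'$ with $p\nmid a'$. Lemma~\ref{congruence} gives $\alpha\in\cO$ such that $a'\mid\nrd\alpha$ and $\alpha\notin r\cO$ for each $r\mid a'$. The elementary divisors of $\alpha$ in $\cO_r\cong\rM_2(\ZZ_r)$ show that $\alpha\cO+a'\cO$ has norm $a'$. Take $I_a=(\alpha\cO+a'\cO)\fP^e$. It is generated at each prime by an element whose norm is $a$ times a unit, which proves the last claim.
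\end{proof}

The next proof finds an isotropic vector by enlarging and then reducing a lattice, in the manner of Simon \cite{Sim05}.

\begin{lemma}\label{common-value}
Given a unimodular lattice $I$ of rank one, one can compute non-zero $x\in I$ and $y\in\cO$ such that $Q(x)=\nrd y\le p^{C_3}$. If $p\ne2$, the common value can be taken to be odd.
\end{lemma}

\begin{proof}
On $\Lambda=I\oplus\cO$, consider the quadratic forms
\[ F(x,y)=Q(x)-\nrd y,\qquad F^+(x,y)=Q(x)+\nrd y. \]
The groups $I^\vee/I$ and $\cO^\vee/\cO$, with the forms $pQ$ and $p\nrd$ modulo $p$, are anisotropic planes over $\FF_p$: each is similar to the norm form of $\cO/\fP=\FF_{p^2}$. They are therefore isometric, and an isometry can be computed by solving quadratic equations in $\FF_p$. Its graph defines a lattice $\Lambda'\supset\Lambda$, of index $p^2$, on which $F$ is integer-valued. The polar form of $F^+$ has determinant $1$ on $\Lambda'$.

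Reduce $\Lambda'$ with respect to $F^+$. The product of the values of $F^+$ on the reduced basis is $O(1)$. If one of these values is less than $1$, then the corresponding vector is a zero of $F$, because $|F|\le F^+$. Otherwise all the values are $O(1)$, so $F$ has bounded coefficients in this basis. It is then one of finitely many indefinite forms in eight variables, each of which is isotropic by Meyer's theorem, and a bounded search finds a zero. In both cases we have a non-trivial zero at which $F^+=O(1)$. Since $p\Lambda'\subset\Lambda$, rescaling gives a primitive zero $v\in\Lambda$ with $F^+(v)=O(p^2)$. Both of its components are non-zero.

Now let $p\ne2$, and let $T_F$ be the polar form of $F$. It is non-degenerate on $\Lambda/2\Lambda$. Both $I/2I$ and $\cO/2\cO$ are isometric to $(\rM_2(\FF_2),\det)$, and each matrix unit is a difference of two invertible matrices. Hence $\Lambda/2\Lambda$ is spanned by the pairs $u=(x,y)$ for which $Q(x)$ and $\nrd y$ are both odd. Choose such a $u$, with coordinates $0$ or $1$, for which $T_F(u,v)$ is odd. Then $T_F(u,v)u-F(u)v$ is a zero of $F$. It is congruent to $u$ modulo $2$, and it has height $p^{O(1)}$.
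\end{proof}

\begin{corollary}\label{norm-equation}
Given a positive rational number $a$ of height at most $H$, one can compute $\xi\in B$, of height $(Hp)^{O(1)}$, such that $\nrd\xi=a$.
\end{corollary}

\begin{proof}
After multiplying by the square of its denominator, we may assume that $a$ is an integer. Apply Lemma~\ref{common-value} to $I_a$. It gives $x,y\in\cO$ with $\nrd x=a\nrd y$ and $0<\nrd y\le p^{C_3}$. Take $\xi=xy^{-1}$.
\end{proof}

\section{Representation of large integers}\label{s:representation}

We now show how to find a vector of given large norm, in a given congruence class, in a Hermitian lattice of rank two. The analytic part of the argument is classical. We give it in full because we need polynomial dependence on the coefficients. We write $e(z)=\exp(2\pi iz)$ and $G[u]=u^tGu$.

\subsection{Quadratic polynomials in six variables}

\begin{proposition}\label{six}
Let $A$ be a positive definite symmetric $6\times6$ integer matrix with even diagonal. Let $K$ be a positive multiple of $2\det A$, and put $G=KA$. Let $\eta\in\ZZ^6$ be non-zero modulo every prime factor of $K$. Suppose that $G$ and $\eta$ have height at most $H$, and put
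\[ P(u)=\tfrac12G[u]+\eta\cdot u. \]
\begin{enumerate}[(i)]
\item For each integer $k\ge(2H)^{C_4}$, the number $\mathcal N(k)$ of $u\in\ZZ^6$ with $P(u)=k$ is at least $k^2(\det G)^{-1/2}$.
\item Given $n\ge(2H)^{C_5}$ with $n\equiv1\bmod4$, one can compute $u\in\ZZ^6$ and $y_1,y_2\in\ZZ$ such that $4P(u)+y_1^2+y_2^2=n$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (i)]
Put $c=G^{-1}\eta$ and $\kappa=\frac12G[c]$, so that $P(u)=\frac12G[u+c]-\kappa$. Put $k'=k+\kappa$, $y=1/k'$ and $X=\lfloor\sqrt{k'}\rfloor$. Then
\[ \mathcal N(k)=\int_{iy}^{1+iy}\Phi(z)\,dz,\qquad \Phi(z)=\sum_{u\in\ZZ^6}e\bigl(z(P(u)-k)\bigr). \]
Divide the path into the Farey arcs of order $X$. On the arc about $a/q$, write $z=a/q+w$ with $w=\beta+iy$. At each end of this arc, $1/(2qX)\le|\beta|\le1/(qX)$. Poisson summation in each residue class modulo $q$ gives
\begin{equation}\label{poisson}
\Phi(z)=\frac{e(-ak/q)\,e(-wk')}{q^6(\det G)^{1/2}(-iw)^3}\sum_{\xi\in\ZZ^6}S(a,q,\xi)\,e\Bigl(\frac{\xi\cdot c}{q}\Bigr)\exp\Bigl(\frac{-\pi iG^{-1}[\xi]}{q^2w}\Bigr),
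\end{equation}
where $S(a,q,\xi)=\sum_{u\bmod q}e((aP(u)+\xi\cdot u)/q)$. Squaring and differencing, we obtain
\begin{equation}\label{gauss}
|S(a,q,\xi)|^2\le q^6\,\#\{v\bmod q:Gv\equiv0\}\le q^6\det G.
\end{equation}
Note also that $|e(-wk')|=\exp(2\pi)$.

Consider first the terms with $\xi\ne0$. Put $t=y/(q^2|w|^2)$. On the arc we have $q^2|w|^2\le X^{-2}+X^2y^2\ll y$, so $t\gg1$. Since $G^{-1}[\xi]\ge|\xi|^2/(6H)$ and $\exp(-s)\ll s^{-4}$ for $s>0$,
\[ \sum_{\xi\ne0}\exp\bigl(-\pi tG^{-1}[\xi]\bigr)\ll H^4t^{-4}\ll H^4t^{-3/2}. \]
By \eqref{gauss}, these terms contribute $\ll H^4q^{-3}|w|^{-3}t^{-3/2}=H^4k'^{3/2}$ to \eqref{poisson}. The same bound holds for their contribution to $\mathcal N(k)$.

In the term with $\xi=0$, extend each arc to the whole line, where
\[ \int_{-\infty}^\infty(-iw)^{-3}e(-wk')\,d\beta=4\pi^3k'^2. \]
The total error in doing so is $\ll\sum_{q\le X}q\cdot q^{-3}(qX)^2\ll k'^{3/2}$. Therefore
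\begin{equation}\label{asymptotic}
\mathcal N(k)=\frac{4\pi^3k'^2}{(\det G)^{1/2}}\sum_{q\le X}A_q+O(H^4k'^{3/2}),
\end{equation}
where
\[ A_q=q^{-6}\sum_{a\in(\ZZ/q\ZZ)^\times}S(a,q,0)\,e(-ak/q). \]

Suppose that a prime $r$ divides both $q$ and $K$. Replacing $u$ by $u+(q/r)v$ multiplies $S(a,q,0)$ by $e(a\eta\cdot v/r)$, which differs from $1$ for a suitable $v$. Hence $A_q=0$. If instead $q$ is coprime to $K$, then $q$ is odd and coprime to $\det G$, and the first inequality in \eqref{gauss} gives $|A_q|\le q^{-2}$. Since $A_1=1$, it follows that
\[ \Bigl|\sum_{q\le X}A_q-1\Bigr|\le\frac{\pi^2}8-1<\frac14. \]
Part (i) now follows from \eqref{asymptotic}, because $k'\ge k$ and $\det G\le H^6$.
\end{proof}

\begin{proof}[Proof of (ii)]
We may assume that the standard basis is reduced for $G$, at the cost of replacing $H$ by $(2H)^{O(1)}$. Then $G[u]\gg\sum_iG_{ii}u_i^2$. If $C_5$ is large enough, then $\kappa\le n/100$, so $P(u)\le n/4$ implies $G[u]\le n$. All such $u$ lie in a box
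\[ |u_i|\le C_6\sqrt{n/G_{ii}}\qquad(1\le i\le6). \]
By Hadamard's inequality, this box contains $\ll n^3(\det G)^{-1/2}$ integer points.

There are $\gg n/\log n$ primes $r\le n/2$ with $r\equiv1\bmod4$. For each of them, $k=(n-r)/4$ is an integer in $[n/8,n/4]$. By (i), the box contains
\[ \gg n^3(\det G)^{-1/2}/\log n \]
points $u$ for which $n-4P(u)$ is such a prime. Sampling uniformly from the box and testing for primality \cite{AKS04}, we find one after $O(\log n)$ trials on average. A representation of a prime congruent to $1$ modulo $4$ as a sum of two squares can be computed \cite{RS86}.
\end{proof}

\subsection{Lattices of rank two}

The lattice in the next proposition need not be unimodular.

\begin{proposition}\label{represent}
Let $L$ be a Hermitian lattice of rank two. Let $M$ be a positive integer divisible by every prime factor of $\det L$. Let $x_0\in L\setminus\{0\}$ and $z\in L\cap x_0B$ be such that $T(x_0,z)$ is coprime to $M$. Suppose that the Gram matrix of $L$, the integer $M$ and the vectors $x_0,z$ have height at most $H$.

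Given an integer $n\ge(Hp)^{C_7}$ with $n\equiv Q(x_0)\bmod M$, one can compute $x\in x_0+ML$ such that $Q(x)=n$.
\end{proposition}

\begin{proof}
The proof has three steps. All objects constructed in the first two steps have height $(Hp)^{O(1)}$.

\subsubsection*{A sum of two squares}
The space $x_0B$ has dimension $4$ over $\QQ$, so there is a non-zero $f_1\in L\cap x_0B$ with $T(f_1,x_0)=T(f_1,z)=0$. Choose a non-zero $v\in L$ with $h(x_0,v)=0$. By Corollary~\ref{norm-equation}, we can compute $\xi\in B$ with $\nrd\xi=Q(f_1)/Q(v)$. Put $f_2=v\xi$. Then $Q(f_2)=Q(f_1)$, and $f_2$ is orthogonal to $x_0B$.

Let
\[ \Lambda=\{u\in L:T(u,f_1)=T(u,f_2)=0\}. \]
This is a primitive $\ZZ$-sublattice of rank $6$ which contains $x_0$ and $z$. Multiplying $f_1$ and $f_2$ by the same positive integer does not change $\Lambda$. We may therefore assume that $f_1,f_2\in ML$ and that $m=Q(f_1)=Q(f_2)$ is divisible by $M\det\Lambda$.

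\subsubsection*{A solution modulo $4m$}
We construct $x_1\in\Lambda\cap(x_0+ML)$ such that
\begin{equation}\label{local-solution}
Q(x_1)\equiv n-m\bmod 4m,\qquad T(x_1,\Lambda)\not\subset r\ZZ\ \text{ for all }r\mid4m.
\end{equation}
Write $4m=K_1K_2$, where $K_2$ is the largest divisor of $4m$ coprime to $M$. Then $M\mid K_1$.

We have $Q(x_0)\equiv n-m\bmod M$, and $T(x_0,z)$ is a unit modulo $M$. Hensel's lemma gives a vector in $x_0+M\ZZ z$ which satisfies both conditions of \eqref{local-solution} with $K_1$ in place of the modulus $4m$.

If $r\mid K_2$, then $r\nmid\det L$. So $\Lambda/r\Lambda$ is a subspace of codimension $2$ in the non-degenerate space $L/rL$ of dimension $8$, and $T$ has rank at least $4$ on it. Lemma~\ref{congruence} gives a vector in $\Lambda$ which satisfies both conditions for the modulus $K_2$.

We combine these two vectors by the Chinese remainder theorem, choosing the coordinates of $x_1$ in a reduced basis of $\Lambda$ to lie in $[0,4m)$.

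\subsubsection*{The exact solution}
By \eqref{local-solution}, $n_0=(n-Q(x_1))/m$ is an integer congruent to $1$ modulo $4$. For $u\in\Lambda$ and $y_1,y_2\in\ZZ$, put
\[ x=x_1+4mu+y_1f_1+y_2f_2\in x_0+ML. \]
Then
\[ Q(x)=Q(x_1)+m\bigl(4P(u)+y_1^2+y_2^2\bigr),\qquad P(u)=4mQ(u)+T(x_1,u). \]
The polynomial $P$ satisfies the hypotheses of Proposition~\ref{six}, with $K=4m$ and with $A$ the Gram matrix of $\Lambda$. If $C_7$ is large enough, part (ii) of that proposition applies to $n_0$, and it yields $Q(x)=n$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

The theorem follows by induction from two constructions. Proposition~\ref{split} lowers the rank by one. Proposition~\ref{last} removes the summand of rank one which remains at the end.

\subsection{Splitting off a free summand}

\begin{proposition}\label{split}
Let $L$ be unimodular of rank $g\ge2$, and let $N\ge(2^gp)^{C_8}$ be coprime to $p$. One can compute a unimodular lattice $L''$ of rank $g-1$ and a similitude $\cO\perp L''\to L$ of multiplier $N^2$.
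\end{proposition}

\begin{proof}
We first find $x\in L$ with $Q(x)=N^2$. Let $v_1$ be the first vector in a reduced basis of $L$. By Lemmas \ref{reduced} and~\ref{congruence}, we can compute $v_2\in L$ with $Q(v_2)\equiv1\bmod Q(v_1)$. After adding $Q(v_1)$ times a basis vector if necessary, we may assume that $v_2\notin v_1B$. The lattice $L_0=v_1\cO\oplus v_2\cO$ has rank two, and its Gram matrix has height $(2^gp)^{O(1)}$ by Lemma~\ref{reduced}(ii).

Put $M=p\det L_0$. Each prime $r$ is coprime to $Q(v_i)$ for some $i$. For this $i$, the form $T$ has rank at least $2$ on $v_i\cO$ modulo $r$. Hence Lemma~\ref{congruence} gives $v\in L_0$ with $Q(v)\equiv1\bmod M$. Since $p\nmid N$, the same lemma applied to $\cO$ gives $\alpha,\beta\in\cO$ with
\[ \nrd\alpha\equiv N^2,\qquad\trd(\bar\alpha\beta)\equiv1\pmod M. \]
In particular $\alpha\ne0$. The vectors $x_0=v\alpha$ and $z=v\beta$ have height $(2^gp)^{O(1)}$, and they satisfy the hypotheses of Proposition~\ref{represent} for $L_0$ and $n=N^2$. That proposition gives $x$.

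Put $e=x/N$, so that $Q(e)=1$. Define
\[ L_1=\{y\in L:h(e,y)\in\cO\}=(L+e\cO)^\#,\qquad L_2=L_1+e\cO. \]
Then
\[ L_2^\#=\{y\in L+e\cO:h(e,y)\in\cO\}=L_2, \]
so $L_2$ is unimodular. Since it contains the vector $e$ of norm $1$, we have $L_2=e\cO\perp L''$ with $L''$ unimodular. Multiplication by $N$ maps $L_2$ into $L$ and is the required similitude.
\end{proof}

\subsection{The last summand}

Here is the local picture behind the next proof. The lattices $\cO$ and $I$ are two vertices of the Bruhat--Tits tree, and we choose a third vertex $Y$ by branching off at their midpoint. One reflection takes $\cO\perp\cO$ to $Y\perp Y$, and another takes $Y\perp Y$ to $\cO\perp I$. We carry this out at all the relevant primes at once, without knowing what they are.

\begin{proposition}\label{last}
Let $I$ be unimodular of rank one, and let $N_1,N_2\ge p^{C_9}$ be coprime to $p$. One can compute a similitude $\cO\perp\cO\to\cO\perp I$ of multiplier $(N_1N_2)^2$.
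\end{proposition}

\begin{proof}
Take $x\in I$ and $y\in\cO$ as in Lemma~\ref{common-value}, with common value $c$. The map $xa\mapsto ya$ is an isometry $I\otimes\QQ\to B$, and we use it to regard $I$ as a lattice in $B$. For $v\in I$ we have $cv=x\,h(x,v)$, so $cI\subset\cO$ after this identification.

Let $b$ be the least positive integer with $bI\subset\cO$. By duality, $b\cO\subset I$. At every prime, $I$ is generated by an element of unit norm. Hence $I_r=\cO_r$ for $r\nmid b$, and also $I_p=\cO_p$, so $p\nmid b$. Since $b\mid c$, we conclude that $b$ is coprime to $2p$ and that $b\le p^{C_3}$.

\subsubsection*{Making $b$ coprime to $N_1N_2$}
Put $N_i'=N_i/\gcd(N_i,b)$. Write $b=b_1b_2$, where $b_2$ is the largest divisor of $b$ coprime to $N_1'N_2'$. If $r\mid b_1$, then $r$ divides some $N_i$ to a higher power than it divides $b$. It follows that $b_1$ divides the integer $d=N_1N_2/(N_1'N_2')$.

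The lattice $I'=b_1I+b_2\cO$ agrees with $I$ at the primes dividing $b_2$, and with $\cO$ at all other primes. So it is unimodular, and $b_1I'\subset I$. Multiplication by $d$ is therefore a similitude $\cO\perp I'\to\cO\perp I$ of multiplier $d^2$. We may thus replace $(I,b,N_1,N_2)$ by $(I',b_2,N_1',N_2')$. This decreases each $N_i$ by a factor of at most $p^{C_3}$.

From now on $b$ is coprime to $2pN_1N_2$. If $b=1$, then $I=\cO$ and we use multiplication by $N_1N_2$. So assume that $b>1$.

\subsubsection*{The midpoint}
Let $\mathfrak a=bI+b\cO$, and let $\cO'$ be the left order of this right $\cO$-ideal. It is a maximal order. Put
\[ J_0=\bar{\mathfrak a},\qquad J_1=I\bar{\mathfrak a}. \]
These are right $\cO'$-modules, and all of these lattices have height $p^{O(1)}$.

Suppose that $r^e$ exactly divides $b$, with $e\ge1$. By the theory of elementary divisors, there is an isomorphism $\cO_r\cong\rM_2(\ZZ_r)$ under which $I_r=\diag(r^e,r^{-e})\cO_r$. With $D=\diag(r^e,1)$, we find that
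\begin{equation}\label{local-description}
\begin{gathered}
\mathfrak a_r=D\cO_r,\qquad\cO'_r=D\cO_rD^{-1},\\
J_{0,r}=\diag(1,r^e)\cO'_r,\qquad J_{1,r}=\diag(r^e,1)\cO'_r.
\end{gathered}
\end{equation}
At all other primes, these four lattices are equal to $\cO_r$. Consequently
\begin{equation}\label{ideal-relations}
J_0+J_1=\cO',\qquad J_0\cap J_1=b\cO',\qquad J_0\mathfrak a=b\cO,\qquad J_1\mathfrak a=bI.
\end{equation}

Let $\mathcal R=\cO'/b\cO'$. By linear algebra, write $1=\varepsilon_0+\varepsilon_1$ in $\mathcal R$, with $\varepsilon_i\in J_i/b\cO'$. By \eqref{local-description}, $\varepsilon_0$ and $\varepsilon_1$ are locally the two diagonal matrix units. In particular, $\varepsilon_0\mathcal R\varepsilon_1$ is cyclic of order $b$. Compute a generator $\varepsilon_{01}$ using the Smith normal form, and solve the linear equation $\varepsilon_{01}\varepsilon_{10}=\varepsilon_0$ for $\varepsilon_{10}\in\varepsilon_1\mathcal R\varepsilon_0$. These four elements are matrix units for an explicit isomorphism
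\[ \mathcal R\cong\rM_2(\ZZ/b\ZZ). \]
Locally it differs from the one given by \eqref{local-description} by conjugation with a diagonal matrix. So it takes $\nrd$ to the determinant, and quaternion conjugation to the adjugate.

For a free direct summand $\lambda\subset(\ZZ/b\ZZ)^2$ of rank one, let $J(\lambda)$ be the set of elements of $\cO'$ whose columns modulo $b$ lie in $\lambda$. Let $\lambda_0,\lambda_1,\lambda_2$ be spanned by $(1,0)^t$, $(0,1)^t$, $(1,1)^t$ respectively. Then $J_0=J(\lambda_0)$ and $J_1=J(\lambda_1)$. The matrices
\[ \kappa_1=\begin{pmatrix}1&-2\\1&-1\end{pmatrix},\qquad\kappa_2=\begin{pmatrix}1&-1\\1&0\end{pmatrix} \]
lie in $\SL_2(\ZZ/b\ZZ)$ and satisfy
\begin{equation}\label{lines}
\kappa_1\lambda_0=\lambda_2,\quad\kappa_1\lambda_2=\lambda_0,\qquad\kappa_2\lambda_0=\lambda_2,\quad\kappa_2\lambda_2=\lambda_1.
\end{equation}

\subsubsection*{Two reflections}
Let $i\in\{1,2\}$. Put $\alpha=\diag(N_i/2,1)\in\mathcal R$, which makes sense because $b$ is odd. By Lemma~\ref{congruence}, compute $\alpha'\in\cO'$ with $\nrd\alpha'\equiv N_i\bmod p$. Choose a column vector $x_0\in\cO'\perp\cO'$, with coordinates in $[0,bp)$, such that
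\[ x_0\equiv(\alpha,-\kappa_i\alpha)^t\bmod b,\qquad x_0\equiv(\alpha',0)^t\bmod p. \]
Then $Q(x_0)\equiv N_i\bmod bp$. A maximal order contains an element of reduced trace $1$, and the extended Euclidean algorithm gives such an $\omega\in\cO'$ of height $p^{O(1)}$. We have $T(x_0,x_0\omega)=Q(x_0)$, which is coprime to $bp$.

Apply Proposition~\ref{represent} to the $\cO'$-lattice $\cO'\perp\cO'$, which has determinant $p^4$, with $M=bp$ and $z=x_0\omega$. If $C_9$ is large enough, we obtain $w_i\equiv x_0\bmod bp$ with $w_i^*w_i=N_i$. Put
\[ R_i=N_i\cdot1-2w_iw_i^*\in\rM_2(\cO'). \]
Then $R_i^*R_i=R_i^2=N_i^2$. Since $2\alpha\bar\alpha=N_i$ and $\bar\kappa_i=\kappa_i^{-1}$ in $\mathcal R$, we also have
\[ R_i\equiv N_i\begin{pmatrix}0&\kappa_i^{-1}\\ \kappa_i&0\end{pmatrix}\pmod b. \]
Hence $R_i$ maps $J(\lambda)\oplus J(\lambda')$ into $J(\kappa_i^{-1}\lambda')\oplus J(\kappa_i\lambda)$. By \eqref{lines},
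\[ R_2R_1(J_0\oplus J_0)\subset R_2\bigl(J(\lambda_2)\oplus J(\lambda_2)\bigr)\subset J_0\oplus J_1. \]
Multiply this inclusion on the right by $b^{-1}\mathfrak a$. By \eqref{ideal-relations}, we obtain
\[ R_2R_1(\cO\oplus\cO)\subset\cO\oplus I. \]
Left multiplication by $R_2R_1$ is $\cO$-linear and has multiplier $(N_1N_2)^2$, as required.
\end{proof}

\subsection{Inductive construction of the similitude}

\begin{proposition}\label{standard}
Let $C_1=\max(C_8,C_9)$. Let $L$ be unimodular of rank $g\ge2$, and let $N_1,\dots,N_{g+1}\ge(2^gp)^{C_1}$ be coprime to $p$. One can compute a similitude $\cO^g\to L$ of multiplier $(N_1\cdots N_{g+1})^2$.
\end{proposition}

\begin{proof}
Proposition~\ref{split} gives a similitude $\cO\perp L''\to L$ of multiplier $N_{g+1}^2$. If $g=2$, we compose it with the similitude of Proposition~\ref{last}.

If $g\ge3$, induction gives a similitude $\cO^{g-1}\to L''$ of multiplier $\nu^2$, where $\nu=N_1\cdots N_g$. Extend it to $\cO^g\to\cO\perp L''$ by multiplication by $\nu$ on the first summand, and compose.

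It remains to check that the running time is polynomial in $g$. We reduce $L''$ before each recursive call. By Lemma~\ref{reduced}(ii) and Cramer's rule, its presentation then has length polynomial in $g$ and $\log p$, independently of the earlier stages. Thus each of the $g$ stages takes expected polynomial time and returns an integer matrix of polynomial length. The product of these matrices also has polynomial length.
\end{proof}

To finish the proof of Theorem~\ref{main}, let $I_a$ be the lattice of Lemma~\ref{ideal}. The inclusion $I_a^g\to\cO^g$ is a similitude of multiplier $a$. Apply Proposition~\ref{standard} to each of $L$, $I_a^g$ and $L'$, using $g+1$ of the integers $N_i$ each time. Reverse the first similitude by Lemma~\ref{reduced}(iii). The composite
\[ L\longrightarrow\cO^g\longrightarrow I_a^g\longrightarrow\cO^g\longrightarrow L' \]
has multiplier $a(N_1\cdots N_{3g+3})^2$. \qed

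\section{Paths and kernels}\label{s:corollaries}

In this section we deduce the two corollaries of section~\ref{ss:applications}.

\subsection{Proof of Corollary~\ref{cor-path}}

Let $j$ be the least integer with $\ell^j\ge(2^gp)^{C_1}$. If $C_2$ is large enough, then $k\ge(6g+6)j$. Apply Theorem~\ref{main} with $N_i=\ell^j$ and $a=\ell^{k-(6g+6)j}$ to obtain a similitude $L'\to L$ of multiplier $\ell^k$. Call its image $L_k$. Then $(L_k,\ell^{-k}h)$ is unimodular.

We construct a lattice $L_1$ with $L_k\subset L_1\subset L$ such that $(L_1,\ell^{-1}h)$ is unimodular. Lemma~\ref{congruence} gives $\alpha,\beta\in\cO$ with $\nrd\alpha\equiv0$ and $\trd(\bar\alpha\beta)\equiv1$ modulo $\ell$. The element $\varepsilon=\bar\alpha\beta$ of $\cO/\ell\cO$ satisfies $\varepsilon+\bar\varepsilon=1$ and $\bar\varepsilon\varepsilon=0$.

The image $W$ of $L_k$ in $L/\ell L$ is a submodule with $W\subset W^\perp$, where orthogonality refers to $h$ modulo $\ell$. Suppose that there exists $x\in W^\perp\setminus W$. After interchanging $\varepsilon$ and $\bar\varepsilon$ if necessary, $x\varepsilon\notin W$. Since $h(x\varepsilon,x\varepsilon)=Q(x)\bar\varepsilon\varepsilon=0$, the submodule $W+x\varepsilon\cO$ is still totally isotropic. After at most $2g$ such enlargements, we reach $W=W^\perp$.

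Let $L_1$ be the preimage of $W$ in $L$. Then
\[ \ell L_1^\#=\{x\in L:h(x,L_1)\subset\ell\cO\}=L_1, \]
so $(L_1,\ell^{-1}h)$ is unimodular. Now repeat the construction with $(L_1,\ell^{-1}h)$ in place of $L$. After $k$ steps we reach a lattice which contains $L_k$ and is unimodular for $\ell^{-k}h$, and so is equal to $L_k$. Every lattice in the chain lies between $\ell^kL$ and $L$, so the computation takes polynomial time. \qed

\subsection{Proof of Corollary~\ref{cor-deuring}}

List the primes not dividing $2p$ in increasing order. Group them into $g+1$ consecutive blocks, ending each block as soon as its product $N_i$ reaches $(2^gp)^{C_1}$. By Chebyshev's estimate, the largest prime used is $O(g(g+\log p))$. Put $N=N_1\cdots N_{g+1}$. Proposition~\ref{standard} gives $X\in\rM_g(\cO)$ with $X^*\Theta X=N^2$. This proves (i) and (ii).

The isogeny $X$ is separable, and its kernel is contained in $E^g[N^2]$. Let $r\mid N$. Since Frobenius acts on $E$ as $\pm p$, the points of $E[r^2]$ are defined over an extension of $\FF_{p^2}$ of degree at most $r^2$. We find a basis of $E[r^2]$ by factoring a division polynomial. We then find the matrices by which the basis of $\cO$ acts, by evaluating each endomorphism and searching through $E[r^2]$. This takes expected time polynomial in $r$ and the length of the input. The $r$-primary part of $\ker X$ is now the kernel of an explicit $2g\times2g$ matrix over $\ZZ/r^2\ZZ$, and generators are found by linear algebra. \qed

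\end{document}
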